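\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\newenvironment{proof}{\noindent{\bf Proof\,\,}}{\hfill$\square$\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bz}{\mathbf 0}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Pz}{{\mathbb P}_0}
\newcommand{\Po}{{\mathbb P}_1}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\fmin}{f_{\rm min}}

\begin{document}
\title{Optimality of Accelerated Inexact Gradient Methods for Machine Learning Without Oracle Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inexact gradient methods solve least squares problems at a linear rate, even without strong convexity, and they store only a few vectors. Their weakness is the condition number $\kappa$: even with acceleration, they need about $\sqrt{\kappa}\ln(1/\epsilon)$ passes over the data to reach accuracy $\epsilon$. This count is known to be optimal among methods that see the data through an oracle or obey a span condition. In data fitting, however, an algorithm can read the samples and process them in any way it likes. In this paper, we show that this freedom does not help unless the memory is nearly quadratic in the dimension $n$. Every algorithm that scans the samples in a fixed order with $n^{2-\delta}$ bits of memory needs $\Omega(\sqrt{\kappa}\ln(1/\epsilon))$ passes, already on i.i.d.~Gaussian data, in a range where $\kappa$ and $1/\epsilon$ may grow polynomially with $n$. We prove corresponding bounds for logistic regression and for incremental methods on finite sums. For two machines that exchange $o(n^2)$ arbitrary bits, we show that the Chebyshev rate is optimal, including its leading constant. The proofs rest on an isoperimetric inequality for random sections, which limits what one round of communication can achieve.
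\end{abstract}

\section{Introduction}
Fitting a linear model to samples $(a_1,b_1),\ldots,(a_M,b_M)\in\R^n\times\R$ leads to the problem
\begin{equation}\label{eq:erm}
\min_{x\in\R^n}\,\,\, f(x)=\frac1M\sum_{i=1}^M \ell(b_i,a_i^Tx).
\end{equation}
The standard examples are least squares regression, where $\ell(u,v)=(u-v)^2$, and logistic regression, where $\ell(u,v)=\ln(1+e^{-uv})$. When the data do not fit in memory or on one machine, the main cost of solving~(\ref{eq:erm}) is the number of times they must be visited. This favors inexact gradient methods (IGMs), which replace $\nabla f$ by a sampled or rounded approximation and keep only a few vectors between visits~\cite{LT93,SLRB11,FS12}. Building on the error bounds of Luo and Tseng~\cite{LT93}, So~\cite{S13} proved that an IGM with geometrically decaying errors has a non--asymptotic linear rate on both examples, whenever a minimizer exists. Strong convexity is not needed.

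The rate does depend on the constant in the error bound. For least squares, this constant is governed by the ratio $\kappa$ of the largest to the smallest non--zero eigenvalue of $\sum_i a_ia_i^T$. An accelerated IGM reaches accuracy $\epsilon$ in $O(\sqrt{\kappa}\ln(1/\epsilon))$ passes with nearly linear memory (apply~\cite{SLRB11} on the span of the $a_i$'s). At the other extreme, memory for $n^2$ numbers allows one to form the normal equations in a single pass. It is therefore natural to ask whether the factor $\sqrt\kappa$ is a defect of gradient methods or a property of the problem. Can some other algorithm, based on sketching, preconditioning or anything else, do better with, say, $n^{1.99}$ bits?

The familiar optimality results do not answer this question. The classical lower bounds~\cite{NY83}, their versions for finite sums~\cite{AB15,WS16,RFGS26} and those for inexact gradients~\cite{VG26} concern methods that learn about $f$ only through an oracle. The same is true of the lower bounds for matrix--vector products~\cite{SER18,BHSW20} and of the memory--query tradeoff in~\cite{MSSV22}. For distributed optimization, Arjevani and Shamir~\cite{AS15} showed that $\Omega(\sqrt\kappa\ln(1/\epsilon))$ rounds are needed, but under a structural assumption on the vectors that a machine may compute. Such restrictions matter. The usual hard instances have sparse or low--rank descriptions, so an algorithm that may read the data can simply store them.

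Much less is known for unrestricted algorithms, whose study goes back to Tsitsiklis and Luo~\cite{TL87}. Quadratic communication lower bounds hold for exact linear algebra~\cite{CS91,VWW20}, but they rely on exactness and do not describe the role of the condition number; see also~\cite{GLPSWY24}. For approximate regression, quadratic memory is necessary in {\it one} pass~\cite{CW09,DKS19}. Sharan et al.~\cite{SSV19} proved that with subquadratic memory, $\Omega(n\ln\ln(1/\epsilon))$ fresh samples are needed on well--conditioned data. They conjectured that in general such algorithms cannot avoid a polynomial dependence on the condition number.

Our main contribution is a set of lower bounds that match the accelerated rates and place no restriction on how the data are processed. To our knowledge, they are the first of this kind.
\begin{itemize}
\item With $n^{2-\delta}$ bits of memory, least squares regression on i.i.d.~Gaussian data requires $\Omega(\sqrt\kappa\ln(1/\epsilon))$ passes (Theorem~\ref{thm:lsq}). The bound carries over to logistic regression (Corollary~\ref{cor:logistic}).
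\item Suppose that the data are split into $K$ blocks, which may be visited in any adaptive order and read in full. Then $\Omega(\sqrt{K\kappa}\ln(1/\epsilon))$ visits are required (Theorem~\ref{thm:sum}). This is the complexity of accelerated incremental gradient methods~\cite{A18,LLZ19}.
\item For two machines that exchange $o(n^2)$ bits, the best linear rate per round lies between the Chebyshev rates for condition numbers $\kappa-1$ and $\kappa$ (Theorem~\ref{thm:sharp}).
\end{itemize}
In the first two results, $\epsilon$ is at most a fixed power of $1/\kappa$ and at least $n^{-c\delta}$, for a constant $c>0$. All three follow from one explicit inequality (Theorem~\ref{thm:main}), which limits how well two parties can approximate a null vector of a Gaussian matrix.

The closest earlier work is that of Dagan et al.~\cite{DKS19}, who introduced an approximate null vector problem, bounded its one--pass complexity and reduced it to regression. We use several other known ideas. Following the likelihood ratio of a planted vector from step to step is the approach of Simchowitz et al.~\cite{SER18} for matrix--vector queries, and our induction over rounds is in the spirit of pointer chasing~\cite{NW93}. Averages over random subspaces were used in communication complexity by Klartag and Regev~\cite{KR11}. The passage from two blocks to $K$ blocks follows Woodworth and Srebro~\cite{WS16}. The new ingredient is the observation that the Busemann--Straus--Grinberg inequality controls an {\it arbitrary} message with exactly the exponent that yields the accelerated rate.

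\section{Preliminaries}
\subsection{The Null Vector Problem}\label{sec:setup}
Let $d$ and $p\ge1$ be integers with $j=d-2p\ge2$, and set
\begin{equation}\label{eq:param}
\gamma=\frac jd,\qquad \rho=\frac{p}{d-p}=\frac{1-\gamma}{1+\gamma}.
\end{equation}
Note that $\rho\ge e^{-2.2\gamma}$ when $\gamma\le1/2$. For $i=1,2$, party $i$ holds a matrix $A_i\in\R^{p\times d}$ with kernel $U_i$. Let $A\in\R^{2p\times d}$ be obtained by stacking $A_1$ and $A_2$, and let $W=U_1\cap U_2$ be its kernel. The parties wish to find a unit vector $z$ for which the Euclidean distance $\dist(z,W)$ is small.

We write $\Pz$ for the law under which the entries of $A$ are independent standard Gaussians. In the analysis we also use a {\it planted} law $\Po$. Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^d$. For a unit vector $y$, let $\mu_y$ be the law of a $p\times d$ matrix with independent $N(\bz,I-yy^T)$ rows. Under $\Po$, we draw $y$ from $\sigma$ and then draw $A_1,A_2$ independently from $\mu_y$. Each $A_i$ then has the law
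$$ \nu=\int\mu_y\,d\sigma(y). $$
Under both $\Pz$ and $\Po$, we have $\dim U_i=d-p$ and $\dim W=j$ almost surely. The following properties are verified in Appendix~\ref{app:planted}.

\begin{prop}\label{prop:planted}{\quad}
\begin{enumerate}
\item[(a)] Under $\Po$, the subspace $U_i$ is uniformly distributed. Given $A_i$, the vector $y$ is uniform on the unit sphere of $U_i$.
\item[(b)] Under $\Po$ and given $A$, the vector $y$ is uniform on the unit sphere of $W$.
\item[(c)] Every event $\cE$ determined by $A$ satisfies $\Pz(\cE)^2\le(2d/j)\,\Po(\cE)$.
\end{enumerate}
\end{prop}

We also need two estimates for spherical caps. If $y$ is uniform on the unit sphere of $\R^k$, where $k\ge2$, then
\begin{equation}\label{eq:cap}
\frac{(1-t^2)^{k/2}}{2k}\le\Pr(y_1\ge t)\le e^{-kt^2/2}\quad\mbox{for }0\le t\le1.
\end{equation}
The upper bound is~\cite[Lemma 2.2]{B97}, and it holds trivially for $t>1$. For the lower bound, let $\omega_k$ be the volume of the unit ball in $\R^k$. The area of the cap is at least that of its base, which is $\omega_{k-1}(1-t^2)^{(k-1)/2}$. The area of the sphere is $k\omega_k\le2k\omega_{k-1}$.

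\subsection{Methods with Limited Memory or Communication}\label{sec:model}
An {\it $(r,B)$--protocol} has $r$ rounds. In each round, the two parties simultaneously announce binary strings of prescribed, possibly zero, lengths. These lengths add up to at most $B$ over the whole protocol. A message is an arbitrary Borel function of the sender's input, the messages of earlier rounds, and a shared random seed that is independent of the inputs. The output is a function of the messages and the seed.

A {\it $P$--pass algorithm with $S$ bits of memory} reads the samples $P$ times in a fixed order. After each sample, it replaces its $S$--bit state by an arbitrary Borel function of the state, the sample, the time and a random seed. The seed is not charged to the memory, and the output is a function of the final state and the seed. If one party holds an initial segment of the samples and the other holds the rest, then they can run the algorithm by announcing its state after each segment. Hence, the algorithm yields a $(2P,2PS)$--protocol.

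We use only the standard rectangle property of protocols. Fix the seed, and let $|s-t|\le1$. An {\it $(s,t)$--record} $\tau$ lists the first $s$ messages of party 1 and the first $t$ messages of party 2. Let $\cA_\tau$ be the set of inputs on which party 1 sends its $s$ listed messages when it receives the listed messages of party 2, and define $\cB_\tau$ symmetrically. Then $\tau$ occurs if and only if $(A_1,A_2)\in\cA_\tau\times\cB_\tau$. Thus, for fixed $(s,t)$, these rectangles partition the input space, and there are at most $2^B$ of them. The set $\cA_\tau$ does not depend on the messages of party 2 after round $s-1$, and likewise for $\cB_\tau$.

\section{A Moment Bound for Likelihood Ratios}
A record tells an observer that $A_1$ lies in a certain Borel set $\cA$. When $\nu(\cA)>0$, the evidence that this gives about the planted vector is the likelihood ratio
$$ L_\cA(y)=\frac{\mu_y(\cA)}{\nu(\cA)}. $$
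The obvious bound is $L_\cA\le1/\nu(\cA)$, which is exponential in the number of bits sent. The next theorem shows that one particular moment is far smaller.

\begin{thm}\label{thm:moment}
Every Borel set $\cA\subset\R^{p\times d}$ with $\nu(\cA)>0$ satisfies
\begin{equation}\label{eq:moment}
\int L_\cA^{\,1+1/\rho}\,d\sigma\le\nu(\cA)^{-1/p}.
\end{equation}
\end{thm}

Both exponents in~(\ref{eq:moment}) matter. The one on the left will determine the convergence rate. The one on the right divides the number of bits by $p$, which is why messages of nearly quadratic length can be handled. The proof uses the following inequality. It is due to Busemann and Straus~\cite{BS60} and Grinberg~\cite{G91} for convex bodies; see Gardner~\cite{G07} for bounded Borel sets.

\begin{fact}\label{fact:bsg}
Let $1\le m\le d-1$, let $U$ be a uniformly distributed $m$--dimensional subspace of $\R^d$, and let $D\subset\R^d$ be a bounded Borel set. Then
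$$ \E\left[\left(\frac{\vol_m(D\cap U)}{\omega_m}\right)^d\right]\le\left(\frac{\vol_d(D)}{\omega_d}\right)^m. $$
\end{fact}

\noindent{\bf Proof of Theorem \ref{thm:moment}\,\,}
Write $L=L_\cA$ and $m=d-p$, so that $1/\rho=m/p$ and $1+1/\rho=d/p$. Let $X=\int L^{d/p}\,d\sigma$, which is positive and finite. Consider the bounded Borel set
$$ D=\left\{ty:\ \|y\|_2=1,\ 0\le t\le L(y)^{1/p}\right\}. $$
For an $m$--dimensional subspace $U$, let $R(U)$ be the average of $L^{m/p}$ over the unit sphere of $U$. Integration in polar coordinates gives
$$ \vol_d(D)=\omega_dX,\qquad \vol_m(D\cap U)=\omega_mR(U). $$
Hence, by Fact~\ref{fact:bsg} and Proposition~\ref{prop:planted}(a), we have $\E_1[R(U_1)^d]\le X^m$, where $\E_1$ denotes expectation under $\Po$. Using Proposition~\ref{prop:planted}(a) again and then H\"older's inequality, we obtain
\begin{eqnarray*}
\nu(\cA)\,X &=& \int\mu_y(\cA)\,L(y)^{m/p}\,d\sigma(y)\\
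\noalign{\smallskip}
&=& \E_1\left[{\bf 1}_\cA(A_1)\,L(y)^{m/p}\right]\\
\noalign{\smallskip}
&=& \E_1\left[{\bf 1}_\cA(A_1)\,R(U_1)\right]\\
\noalign{\smallskip}
&\le& \nu(\cA)^{1-1/d}X^{m/d}.
\end{eqnarray*}
Thus $X^{p/d}\le\nu(\cA)^{-1/d}$, which is~(\ref{eq:moment}). \hfill$\square$

\section{Convergence Analysis of Arbitrary Protocols}\label{sec:conv}
Consider an $(r,B)$--protocol whose output $z$ is a unit vector. Fix its seed and run it under $\Po$. For $s=0,1,\ldots,r$, define
$$ \alpha_s=L_{\cA_\tau}(y),\qquad \beta_s=L_{\cB_\tau}(y), $$
where $\tau$ is the $(s,s)$--record of the run and $y$ is the planted vector. These random variables are defined almost surely, and $\alpha_0=\beta_0=1$. They measure the evidence for $y$ that each party has supplied in the first $s$ rounds. The next proposition says, roughly, that a party can supply more evidence only if it has first received more.

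\begin{prop}\label{prop:step}
For $s=1,\ldots,r$ and all $u,v\in\R$, we have
$$ \Po\left(\alpha_s>e^u,\ \beta_{s-1}\le e^v\right)\le\exp\left(v-\frac u\rho+\frac Bp\right). $$
The same bound holds with $\alpha$ and $\beta$ interchanged.
\end{prop}
\begin{proof}
For a record $\tau$, put $q_\tau=\nu(\cA_\tau)\nu(\cB_\tau)$. Records with $q_\tau=0$ have probability zero under $\Po$ and will be omitted. The rectangles of the $(s,t)$--records form a partition, so $\sum_\tau q_\tau=1$. Given $y$, the record $\tau$ has probability $\mu_y(\cA_\tau)\mu_y(\cB_\tau)$. Therefore, every non--negative function $h$ satisfies
\begin{equation}\label{eq:change}
\E_1\left[h(\tau,y)\right]=\sum_\tau q_\tau\int h(\tau,y)\,L_{\cA_\tau}(y)\,L_{\cB_\tau}(y)\,d\sigma(y).
\end{equation}
We apply this to the $(s,s-1)$--record, for which $\alpha_s=L_{\cA_\tau}(y)$ and $\beta_{s-1}=L_{\cB_\tau}(y)$. On the event in question, we have $\alpha_s\beta_{s-1}\le e^{v-u/\rho}\alpha_s^{1+1/\rho}$. By Theorem~\ref{thm:moment} and the inequality $\nu(\cA_\tau)\ge q_\tau$, the probability of this event is at most
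$$ e^{v-u/\rho}\sum_\tau q_\tau\int L_{\cA_\tau}^{\,1+1/\rho}\,d\sigma\le e^{v-u/\rho}\sum_\tau q_\tau\left(\frac1{q_\tau}\right)^{1/p}. $$
There are at most $2^B$ records, so Jensen's inequality bounds the last sum by $2^{B/p}\le e^{B/p}$. The second claim follows by symmetry.
\end{proof}

Iterating Proposition~\ref{prop:step} gives a tail bound for the correlation between the output and the planted vector. By~(\ref{eq:param}), we have
\begin{equation}\label{eq:cr}
c_r:=\gamma\left(1+2\sum_{i=1}^r\rho^i\right)=1-(1-\gamma)\rho^r.
\end{equation}

\begin{prop}\label{prop:tail}
For all $\theta>0$, we have
$$ \Po\left(y^Tz\ge\theta\right)\le(2r+1)\exp\left(\frac Bp-\frac{j\theta^2}{2c_r}\right). $$
\end{prop}
\begin{proof}
Let $\lambda=j\theta^2/(2c_r)$ and $u_s=\lambda\sum_{i=1}^s\rho^i$, so that $u_0=0$ and $u_s=\rho(u_{s-1}+\lambda)$. Suppose that $\max\{\alpha_r,\beta_r\}>e^{u_r}$. Then there is a first index $s\ge1$ with $\max\{\alpha_s,\beta_s\}>e^{u_s}$. For this $s$, one of the two events in Proposition~\ref{prop:step} occurs with $(u,v)=(u_s,u_{s-1})$. Hence,
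$$ \Po\left(\max\{\alpha_r,\beta_r\}>e^{u_r}\right)\le2r\,e^{B/p-\lambda}. $$
Next, the output is a function $z_\tau$ of the $(r,r)$--record. By~(\ref{eq:change}) and~(\ref{eq:cap}),
\begin{eqnarray*}
\Po\left(y^Tz\ge\theta,\ \max\{\alpha_r,\beta_r\}\le e^{u_r}\right) &\le& e^{2u_r}\sum_\tau q_\tau\,\sigma\left\{y:y^Tz_\tau\ge\theta\right\}\\
&\le& e^{2u_r-d\theta^2/2}.
\end{eqnarray*}
By~(\ref{eq:cr}), we have $d\theta^2/2=\lambda c_r/\gamma=\lambda+2u_r$, so the last expression equals $e^{-\lambda}$. Adding the two bounds completes the proof.
\end{proof}

If $z$ were in $W$, then Proposition~\ref{prop:planted}(b) would give $y^Tz$ a tail of about $e^{-j\theta^2/2}$ for small $\theta$. Since $c_r<1$, the tail in Proposition~\ref{prop:tail} is lighter. Comparing the two yields our main result.

\begin{thm}\label{thm:main}
Let $z$ be the unit vector output by any randomized $(r,B)$--protocol. Then, for every $\eta\in(0,1]$,
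\begin{equation}\label{eq:main}
\Pz\left(\dist(z,W)^2\le(1-\gamma)\rho^r-\eta\right)\le2\sqrt{d(2r+1)}\,\exp\left(\frac B{2p}-\frac{j\eta^2}{16}\right).
\end{equation}
\end{thm}
\begin{proof}
It suffices to prove~(\ref{eq:main}) for each value of the seed. The event $\cE$ in~(\ref{eq:main}) is then determined by $A$. Let $\Pi_W$ be the orthogonal projection onto $W$. On $\cE$, we have
$$ \|\Pi_Wz\|_2^2\ge c_r+\eta\ge c_r(1+\eta). $$
Set $t^2=\eta/(1+\eta)$ and $\theta^2=c_r\eta$, so that $t\|\Pi_Wz\|_2\ge\theta$ on $\cE$. Under $\Po$ and given $A$, the vector $z$ is fixed and $y$ is uniform on the unit sphere of the $j$--dimensional space $W$. The lower bound in~(\ref{eq:cap}) therefore gives
$$ \Po\left(y^Tz\ge\theta\right)\ge\Po(\cE)\cdot\frac{(1+\eta)^{-j/2}}{2j}. $$
Combining this with Proposition~\ref{prop:tail} and the inequality $\eta-\ln(1+\eta)\ge\eta^2/4$, we get
$$ \Po(\cE)\le2j(2r+1)\exp\left(\frac Bp-\frac{j\eta^2}8\right). $$
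Now~(\ref{eq:main}) follows from Proposition~\ref{prop:planted}(c).
\end{proof}

For fixed $\gamma$ and $r$, Theorem~\ref{thm:main} says that $o(d^2)$ bits cannot bring the squared distance below $(1-\gamma)\rho^r-o(1)$. To pass from distances to objective values, we need an error bound for the system $Az=\bz$. It is supplied by the following estimate.

\begin{fact}\label{fact:sv}
(\cite[Theorem II.13]{DS01}) Let $G$ be a $k\times d$ standard Gaussian matrix with $k\le d$, and let $t\ge0$. Its extreme singular values satisfy $s_{\rm min}(G)\ge\sqrt d-\sqrt k-t$ and $s_{\rm max}(G)\le\sqrt d+\sqrt k+t$, each with probability at least $1-e^{-t^2/2}$.
\end{fact}

\begin{coro}\label{cor:stream}
Let $\gamma\le1/2$ and $\eta\in(0,1/4)$, and suppose that
\begin{equation}\label{eq:budget}
P\le\frac1{5\gamma}\ln\frac1{4\eta},\qquad PS\le\frac{\gamma\eta^2d^2}{128}.
\end{equation}
Then the unit vector $z$ output by any $(2P,2PS)$--protocol satisfies
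$$ \Pz\left(\frac{\|Az\|_2^2}{2p}\le\frac{\gamma^2\eta}{16}\right)\le2\sqrt{d(4P+1)}\,e^{-\gamma\eta^2d/32}+e^{-\gamma^2d/32}. $$
\end{coro}
The proof is given in Appendix~\ref{app:stream}.

\section{Applications to Data Fitting Problems}
We now convert the results of Section~\ref{sec:conv} into lower bounds for regression. Throughout, $\fmin$ denotes the optimal value of the problem at hand.

\subsection{Least Squares Regression}
Let $M$ be even, and let $(a_1,b_1),\ldots,(a_M,b_M)$ be independent standard Gaussian vectors in $\R^{n+1}$. Consider
\begin{equation}\label{eq:lsq}
f(x)=\frac1M\sum_{i=1}^M\left(a_i^Tx-b_i\right)^2,\qquad\mbox{where }\ \gamma=1-\frac M{n+1}\in\left(0,\frac12\right].
\end{equation}
Here $\fmin=0$ almost surely, and $f(\bz)$ is concentrated around $1$. When $M<n$, the function $f$ is not strongly convex, as in the setting of~\cite{S13}. If $\gamma^2n$ is large, then Fact~\ref{fact:sv} shows that $\kappa=O(1/\gamma^2)$ with high probability.

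\begin{thm}\label{thm:lsq}
Fix $\delta\in(0,1)$, let $n$ be sufficiently large in terms of $\delta$, and suppose that $n^{-\delta/3}\le\epsilon<\gamma^2/64$. Consider any $P$--pass algorithm for~(\ref{eq:lsq}) with $S\le n^{2-\delta}$ bits of memory, where
$$ P\le\frac1{5\gamma}\ln\frac{\gamma^2}{64\epsilon}. $$
Then its output $x$ satisfies $f(x)-\fmin>\epsilon$ with probability at least $1-\exp(-n^{1/3})$.
\end{thm}
\begin{proof}
Take $d=n+1$ and $p=M/2$, and let $A$ have rows $(a_i^T,b_i)$. The algorithm yields a $(2P,2PS)$--protocol that outputs $z=(x,-1)/\|(x,-1)\|_2$, and $\|Az\|_2^2/(2p)\le f(x)$.

We apply Corollary~\ref{cor:stream} with $\eta=16\epsilon/\gamma^2$. The first condition in~(\ref{eq:budget}) is our assumption on $P$. The second holds for large $n$, because
$$ PS\le\frac{n^{2-\delta}\ln n}\gamma\qquad\mbox{and}\qquad\frac{\gamma\eta^2d^2}{128}=\frac{2\epsilon^2d^2}{\gamma^3}\ge\frac{8n^{2-2\delta/3}}\gamma. $$
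Finally, we have $\gamma\eta^2d/32\ge64n^{1/3}$, $\gamma^2d/32\ge2n^{2/3}$ and $P\le n$. These give the stated probability.
\end{proof}

For $n^{-\delta/3}\le\epsilon\le(\gamma^2/64)^2$, Theorem~\ref{thm:lsq} shows that more than $\ln(1/\epsilon)/(10\gamma)$ passes are necessary. An accelerated IGM needs $O(\ln(1/\epsilon)/\gamma)$ passes and nearly linear memory. Hence, in this range, raising the memory to $n^{2-\delta}$ bits and allowing arbitrary computation saves at most a constant factor.

\medskip
\noindent{\bf Remarks.} (i) Since the samples are i.i.d., the theorem also holds if they are shuffled once before the first pass.

(ii) Corollary~\ref{cor:stream} covers larger condition numbers as well. Let $n$ be large and $n\le S\le10^{-4}n^2$. Choose $M$ so that $40\sqrt S\le\gamma d\le42\sqrt S$, and take $\eta=1/8$. Then~(\ref{eq:budget}) holds for all $P\le n/(310\sqrt S)$, and $\gamma^2\eta/16\ge1/n$. Thus, reaching accuracy $1/n$ with probability $1/2$ requires $\Omega(n/\sqrt S)$ passes. With nearly linear memory, this is nearly $\sqrt n$.

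\subsection{Logistic Regression}
Let $N$ be even with $\gamma=1-N/n\in(0,1/2]$, and let $a_0,a_1,\ldots,a_N$ be independent standard Gaussian vectors in $\R^n$. The data set consists of $(a_i,1)$ and $(a_i,-1)$ for $i=1,\ldots,N$ in this order, followed by $N+1$ copies of $(a_0/\sqrt N,1)$ and $N$ copies of $(a_0/\sqrt N,-1)$. The sum of the outer products of the features lies between $2$ and $3$ times $\sum_{i=0}^Na_ia_i^T$. Hence, if $\gamma^2n$ is large, we again have $\kappa=O(1/\gamma^2)$ with high probability.

\begin{coro}\label{cor:logistic}
Let $f$ be the logistic regression objective for this data set, and let $\delta,n,\epsilon,P,S$ be as in Theorem~\ref{thm:lsq}. With probability at least $1-2\exp(-n^{1/3})$, the output of any $P$--pass algorithm with $S$ bits of memory satisfies
$$ f(x)-\fmin>\frac\epsilon{144}\left(f(\bz)-\fmin\right). $$
\end{coro}
The reason is that near its minimum, the loss of each pair of opposite labels behaves like a square. The details are in Appendix~\ref{app:logistic}.

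\subsection{Incremental and Distributed Methods}
We now allow the algorithm to choose which part of the data to visit. Let $\cQ(n,K,\kappa)$ be the class of least squares problems
$$ f(x)=\frac1K\sum_{i=1}^Kf_i(x),\qquad f_i(x)=\frac12\|E_ix-h_i\|_2^2 $$
on $\R^n$ in which each $E_i$ has spectral norm at most $1$, $\|h_i\|_2\le1$ and $\nabla^2f\succeq I/\kappa$. A lower bound for this class also holds for any larger class in which an error bound replaces strong convexity.

An {\it incremental algorithm with $T$ steps and $S$--bit messages} works as follows. At each step, it chooses an index $i$ as a function of the earlier messages and a random seed. It then writes an $S$--bit message, which is an arbitrary Borel function of the entire block $(E_i,h_i)$, the earlier messages and the seed. Its output is a function of the messages and the seed. This covers every algorithm that keeps $S$ bits between visits to the blocks.

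Our hard instances are built from one pair of functions. In the setting of Section~\ref{sec:setup}, let $\Pi_i$ be the orthogonal projection onto $U_i$. Fix a unit vector $u\in\R^d$, and put $w=\Pi_Wu$ and
\begin{equation}\label{eq:pair}
F(x)=\frac12\|\Pi_1x\|_2^2+\frac12\|\Pi_2(x-u)\|_2^2.
\end{equation}
Party $i$ knows the $i$--th term. The next proposition, proved in Appendix~\ref{app:pair}, bounds the condition number of $F$ and shows that an approximate minimizer reveals a vector close to $W$.

\begin{prop}\label{prop:pair}
Under $\Pz$, the following hold.
\begin{enumerate}
\item[(a)] If $\theta>0$ and $t=(\arcsin\gamma-\theta)\sqrt p-3\ge0$, then $\Pi_1+\Pi_2\succeq(1-\cos\theta)I$ with probability at least $1-e^{-t^2/2}$.
\item[(b)] We have $\|w\|_2^2\ge\gamma/2$ with probability at least $1-8/j$.
\item[(c)] If $x\in\R^d$ and $z$ is a unit vector whose span contains $\Pi_1x$, then
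$$ F(x)-\min F\ge\frac18\|w\|_2^2\,\dist(z,W)^2. $$
\end{enumerate}
\end{prop}

\begin{thm}\label{thm:sum}
There is an absolute constant $C$ with the following property. Fix $\delta\in(0,1)$, let $n$ be sufficiently large in terms of $\delta$, and suppose that
$$ K\ge2,\qquad CK\le\kappa\le1/\epsilon\le n^{\delta/10},\qquad S\le n^{2-\delta}. $$
Suppose that an incremental algorithm with $T$ steps and $S$--bit messages achieves $f(x)-\fmin\le\epsilon$ with probability at least $3/4$ on every problem in $\cQ(n,K,\kappa)$. Then
$$ T\ge\frac1{720}\sqrt{K\kappa}\,\ln\frac1\epsilon. $$
\end{thm}
\begin{proof}
Let $K'=\lfloor K/2\rfloor\ge K/3$ and $d=\lfloor n/K'\rfloor\ge n/K$. Choose $p$ so that
$$ 3\sqrt{K/\kappa}\le\gamma\le6\sqrt{K/\kappa}. $$
This is possible for large $n$. If $C\ge144$, then $\gamma\le1/2$ and $p\ge d/4$.

Place independent copies $F_1,\ldots,F_{K'}$ of~(\ref{eq:pair}) on disjoint groups of $d$ coordinates, and let $f_{2l-1},f_{2l}$ be the two terms of $F_l$. Add $x_i^2/2$ to $f_1$ for each unused coordinate $i$, and let $f_K=0$ if $K$ is odd. We have $1-\cos(\gamma/2)\ge\gamma^2/9\ge K/\kappa$ and $\gamma^2p\ge n/\kappa\ge n^{0.9}$. By Proposition~\ref{prop:pair}(a) with $\theta=\gamma/2$ and a union bound, the problem belongs to $\cQ(n,K,\kappa)$ with probability $1-o(1)$.

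If the algorithm succeeds, then the optimality gaps of the $F_l$'s add up to at most $K\epsilon\le3K'\epsilon$. Hence, at most a quarter of them exceed $12\epsilon$. Also, at most a quarter of the pairs are visited more than $4T/K'$ times. Choose $l$ uniformly at random. With probability at least $3/8-o(1)$, pair $l$ has gap at most $12\epsilon$, is visited at most $4T/K'$ times, and satisfies the bound in Proposition~\ref{prop:pair}(b).

We now construct a protocol. The two parties use their inputs as pair $l$. They draw $l$, the other pairs and the randomness of the algorithm from the shared seed. Only visits to pair $l$ require communication, and they simulate up to $\lfloor4T/K'\rfloor$ such visits, one per round. Let $x\in\R^d$ be the part of the output that belongs to pair $l$ (and $x=\bz$ if the simulation is unfinished). In one more round, party 1 takes a unit vector whose span contains $\Pi_1x$ and announces the nearest point $z$ of an $\epsilon^{1/4}$--net of the sphere. This takes $O(d\ln n)$ bits. Since $\sqrt\epsilon\le\gamma/4$, Proposition~\ref{prop:pair}(c) shows that with probability at least $3/8-o(1)$,
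\begin{equation}\label{eq:success}
\dist(z,W)^2\le\left(\sqrt{192\epsilon/\gamma}+\epsilon^{1/4}\right)^2\le\eta:=64\sqrt\epsilon.
\end{equation}

Suppose that $T\le K'\ln(1/\epsilon)/(40\gamma)$. Then the protocol has $r\le1+\ln(1/\epsilon)/(10\gamma)$ rounds, and
$$ (1-\gamma)\rho^r\ge\epsilon^{0.22}/6\ge2\eta, $$
where the last inequality holds if $C$ is large enough. Moreover,
$$ B\le2rS+O(d\ln n)=O\left(n^{2-0.95\delta}\ln n\right), $$
while $pj\eta^2=\Omega(n^{2-0.35\delta})$ and $j\eta^2=\Omega(n^{1-0.25\delta})$. By Theorem~\ref{thm:main}, the probability of~(\ref{eq:success}) is $o(1)$, which is a contradiction. Hence $T>K'\ln(1/\epsilon)/(40\gamma)\ge\sqrt{K\kappa}\ln(1/\epsilon)/720$.
\end{proof}

In the range of Theorem~\ref{thm:sum}, accelerated variance--reduced methods need $T=O(\sqrt{K\kappa}\ln(1/\epsilon))$ component gradients~\cite{A18,LLZ19}. They keep $O(1)$ vectors, and on our class each of their steps is an affine map of norm $n^{O(1)}$. Thus, even the crude choice of $O(T\ln n)$ bits per coordinate makes rounding errors negligible. It follows that for $\delta\le1/2$ and $S=n^{2-\delta}$, the theorem is tight up to a constant factor.

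For two machines, we can also determine the leading constant. Let
$$ q(\kappa)=\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^2. $$
Fix $r$ and $\kappa$. On $\cQ(n,2,\kappa)$, the Chebyshev iteration with rounded gradients is an $(r,O(n\ln n))$--protocol that achieves $f(x)-\fmin\le2q(\kappa)^r+o(1)$.

\begin{thm}\label{thm:sharp}
For each $\kappa>2$, there are a constant $c(\kappa)>0$ and distributions on the classes $\cQ(n,2,\kappa)$ with the following property. For any fixed $r$ and any sequence of $(r,o(n^2))$--protocols in which party $i$ holds $(E_i,h_i)$, the output satisfies
$$ f(x)-\fmin\ge c(\kappa)\,q(\kappa-1)^r $$
with probability tending to $1$ as $n\to\infty$.
\end{thm}
\begin{proof}
Define $\theta\in(0,\pi/2)$ by $\cos\theta=1-2/\kappa$, and let $\gamma_*=\sin\theta=2\sqrt{\kappa-1}/\kappa$. Then $(1-\gamma_*)/(1+\gamma_*)=q(\kappa-1)$. Take $d=n$, choose $p$ so that $n^{-1/4}\le\gamma-\gamma_*\le2n^{-1/4}$, and let $f=F/2$. By Proposition~\ref{prop:pair}(a), we have $f\in\cQ(n,2,\kappa)$ with probability $1-o(1)$. Our distribution is the law of $f$ conditioned on this event, so it suffices to argue under $\Pz$.

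Append one round in which party 1 announces, to within $1/n$, a unit vector $z$ whose span contains $\Pi_1x$. The total number of bits is still $o(n^2)$. Applying Theorem~\ref{thm:main} with $\eta\to0$ slowly enough, we get
$$ \dist(z,W)^2\ge(1-\gamma_*)\,q(\kappa-1)^{r+1}-o(1) $$
with probability $1-o(1)$. By Proposition~\ref{prop:pair}(b,c), we also have $f(x)-\fmin\ge\gamma\,\dist(z,W)^2/32$ with probability $1-o(1)$. The theorem follows with $c(\kappa)=\gamma_*(1-\gamma_*)q(\kappa-1)/40$.
\end{proof}

Both $\ln(1/q(\kappa))$ and $\ln(1/q(\kappa-1))$ are asymptotic to $4/\sqrt\kappa$. Thus, if we let $n\to\infty$, then $\epsilon\to0$ and then $\kappa\to\infty$, the optimal number of rounds is $(1/4+o(1))\sqrt\kappa\ln(1/\epsilon)$.

\section{Concluding Remarks}
We have shown that the dependence of inexact gradient methods on the condition number, once it has been reduced by acceleration, is not caused by their use of gradients. In the models and parameter ranges above, it is shared by every algorithm with $n^{2-\delta}$ bits of memory or of communication per step. The same constant that governs the upper bounds through an error bound thus governs the lower bounds as well.

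Three questions remain open. First, our argument needs a fixed division of the data into large blocks. It does not cover a new shuffle in every pass or an unlimited stream of fresh samples, so it does not settle the conjecture of~\cite{SSV19} in its original model. Second, the additive term $\eta$ in Theorem~\ref{thm:main} limits the factor $\ln(1/\epsilon)$ to $O(\ln n)$, and it would be interesting to treat higher accuracies. Third, we bound the number of rounds when the messages are long. We do not know whether $\Omega(n\sqrt\kappa)$ bits are needed in total when arbitrarily many short messages are allowed.

\section*{Appendix}
\appendix

\section{Proof of Proposition \ref{prop:planted}}\label{app:planted}
Let $G$ be one of $A_1,A_2,A$, and let $k\le d-2$ be its number of rows. Under either law, $G$ has rank $k$ almost surely. Write $G=(GG^T)^{1/2}V$, where $V$ has orthonormal rows. Under $\Po$, the rows of $V$ together with $y$ form an orthonormal $(k+1)$--frame. For any orthogonal matrix $O$, the map $(G,y)\mapsto(GO^T,Oy)$ preserves both the law of $(G,y)$ and the matrix $GG^T$. The orthogonal group acts transitively on frames, so the frame is uniformly distributed and independent of $GG^T$. This proves (a) and (b).

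Now take $G=A$. Under $\Pz$, too, $V$ is uniformly distributed and independent of $AA^T$. The matrix $AA^T$ has the Wishart distribution with $d$ degrees of freedom under $\Pz$, and with $d-1$ degrees of freedom under $\Po$. By the formula for the Wishart density, the law of $A$ under $\Po$ has density
$$ J=\frac{\det(AA^T)^{-1/2}}{\E_0\left[\det(AA^T)^{-1/2}\right]} $$
with respect to $\Pz$. Under $\Pz$, the determinant is a product of independent $\chi_i^2$ variables with $i=j+1,\ldots,d$. Since $\E[\chi_i^2]=i$ and $\E[\chi_i^{-2}]=1/(i-2)$, Jensen's inequality gives
$$ \E_0\left[\frac1J\right]\le\prod_{i=j+1}^d\sqrt{\frac i{i-2}}=\sqrt{\frac{d(d-1)}{j(j-1)}}\le\frac{2d}j. $$
Part (c) follows from the Cauchy--Schwarz inequality $\Pz(\cE)^2\le\E_0[J{\bf 1}_\cE]\cdot\E_0[1/J]$.

\section{Proof of Corollary \ref{cor:stream}}\label{app:stream}
We have $\sqrt d-\sqrt{2p}\ge\gamma\sqrt d/2$. By Fact~\ref{fact:sv} with $t=\gamma\sqrt d/4$, the bound $s_{\rm min}(A)^2\ge\gamma^2d/16$ fails with probability at most $e^{-\gamma^2d/32}$. When it holds, the event in the corollary implies that
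$$ \dist(z,W)^2\le\frac{\|Az\|_2^2}{s_{\rm min}(A)^2}\le\eta. $$
The first condition in~(\ref{eq:budget}) gives $(1-\gamma)\rho^{2P}\ge e^{-4.4\gamma P}/2\ge2\eta$, so that $\eta\le(1-\gamma)\rho^{2P}-\eta$. With $B=2PS$, the second gives $B/(2p)\le4PS/d\le\gamma\eta^2d/32$. It remains to apply Theorem~\ref{thm:main} with $r=2P$.

\section{Proof of Corollary \ref{cor:logistic}}\label{app:logistic}
Take $d=n$ and $p=N/2$, and let $A$ have rows $a_1^T,\ldots,a_N^T$. We regard $a_0$ as part of the shared seed. Since $\ln(1+e^{-t})=\ln(2\cosh(t/2))-t/2$, we have
$$ (4N+1)\left(f(x)-f(\bz)\right)=2\sum_{i=1}^N\ln\cosh\frac{a_i^Tx}2+\psi\left(\frac{a_0^Tx}{\sqrt N}\right), $$
where $\psi(s)=(2N+1)\ln\cosh(s/2)-s/2$. Let $\Delta=-\min\psi$. Almost surely, $a_0$ is not orthogonal to $W$, so the minimum of $f$ is attained and $(4N+1)(f(\bz)-\fmin)=\Delta$. From $\psi'(0)=-1/2$ and $\psi''\le(2N+1)/4$, we get $\Delta\ge1/(4N+2)\ge1/(6N)$. The minimizer of $\psi$ is $\ln(1+1/N)$ and $\psi(s)\ge-s/2$, so $\Delta\le1/2$.

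Suppose that $f(x)-\fmin\le\epsilon'(f(\bz)-\fmin)$, where $\epsilon'=\epsilon/144\le1/2$. Then
$$ 2\sum_{i=1}^N\ln\cosh\frac{a_i^Tx}2\le\epsilon'\Delta\le\frac14\qquad\mbox{and}\qquad\psi\left(\frac{a_0^Tx}{\sqrt N}\right)\le-\frac\Delta2. $$
The first inequality forces $|a_i^Tx|\le2$ for $i=1,\ldots,N$. As $\ln\cosh t\ge t^2/3$ for $|t|\le1$, it yields $\|Ax\|_2^2\le6\epsilon'\Delta$. The second inequality yields $a_0^Tx\ge\Delta\sqrt N$. Except with probability $e^{-n/8}$, we have $\|a_0\|_2^2\le2n\le4N$, and hence $\|x\|_2\ge\Delta/2$. The unit vector $z=x/\|x\|_2$ then satisfies
$$ \frac{\|Az\|_2^2}{2p}\le\frac{24\epsilon'}{N\Delta}\le144\epsilon'=\epsilon. $$
By Corollary~\ref{cor:stream} and the estimates in the proof of Theorem~\ref{thm:lsq}, this has probability at most $\exp(-n^{1/3})$.

\section{Proof of Proposition \ref{prop:pair}}\label{app:pair}
We use the following form of Gordon's theorem, which results from combining his bound on the expectation with Gaussian concentration.

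\begin{fact}\label{fact:gordon}
(cf.~\cite{G88}) Let $D$ be a closed subset of the unit sphere of $\R^d$, and let $\mathrm{width}(D)=\E[\max_{x\in D}g^Tx]$, where $g$ is a standard Gaussian vector. If $G$ is an $m\times d$ standard Gaussian matrix and $0\le t\le\sqrt{m-1}-\mathrm{width}(D)$, then $\ker G$ meets $D$ with probability at most $e^{-t^2/2}$.
\end{fact}

\begin{enumerate}
\item[(a)] Let $m=d-p$ and $\theta_0=\arcsin\gamma$, and define $\phi\in(0,\pi/4)$ by $\sin\phi=\sqrt{p/d}$. Since $\cos2\phi=\gamma$, we have $\phi+\theta_0=\pi/2-\phi$. Condition on $U_2$, and let $D$ be the set of unit vectors $x$ with $\|\Pi_2x\|_2\le\sin\theta$. A $\chi_k$ variable has mean at most $\sqrt k$ and variance at most $1$. Hence,
$$ \mathrm{width}(D)=\E\left[\max_{0\le\theta'\le\theta}\left(\chi_p\cos\theta'+\chi_m\sin\theta'\right)\right]\le\sqrt d\,\sin(\phi+\theta)+\sqrt2. $$
We have $\sqrt m=\sqrt d\sin(\phi+\theta_0)$, and the concavity of the sine gives
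$$ \sqrt m-\sqrt d\,\sin(\phi+\theta)\ge\sqrt d\,(\theta_0-\theta)\cos(\phi+\theta_0)=(\theta_0-\theta)\sqrt p. $$
It follows that $\sqrt{m-1}-\mathrm{width}(D)\ge t$. The subspace $U_1^\perp$ is independent of $U_2$ and is distributed as the kernel of an $m\times d$ standard Gaussian matrix. By Fact~\ref{fact:gordon}, it misses $D$ with probability at least $1-e^{-t^2/2}$.

Suppose that it does, and let the columns of $V_i$ be an orthonormal basis of $U_i^\perp$. Then $V_1^TV_2$ has spectral norm at most $\cos\theta$. The matrix $2I-\Pi_1-\Pi_2=V_1V_1^T+V_2V_2^T$ has the same non--zero eigenvalues as
$$ \left[\begin{array}{cc}I&V_1^TV_2\\V_2^TV_1&I\end{array}\right], $$
and these are at most $1+\cos\theta$. This proves (a).

\item[(b)] The subspace $W$ is uniformly distributed, so $\|w\|_2^2$ has the beta distribution with parameters $j/2$ and $(d-j)/2$. Its mean is $\gamma$ and its variance is at most $2\gamma/d$. Chebyshev's inequality gives (b).

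\item[(c)] A minimizer $x^*$ of $F$ satisfies $\Pi_1x^*=\Pi_2(u-x^*)$. This common vector $v$ lies in $U_1\cap U_2=W$. Applying $\Pi_W$ gives $v=\Pi_Wx^*=w-\Pi_Wx^*$, so $v=w/2$. Since $F$ is quadratic,
$$ F(x)-\min F\ge\frac12\|\Pi_1(x-x^*)\|_2^2=\frac18\|2\Pi_1x-w\|_2^2. $$
We may assume that $w\ne\bz$. Let $\varphi$ be the angle between $w$ and $z$. The vector $2\Pi_1x$ lies in the span of $z$, so $\|2\Pi_1x-w\|_2\ge\|w\|_2\sin\varphi$. Finally, $\sin\varphi\ge\dist(z,W)$ because $w\in W$.
\end{enumerate}

\end{document}
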